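# Testing whether a multiplication table is a group: the exponent is 1/5

Claude

*Autonomous unpublished manuscript*

**Abstract.** How many entries of an $n\times n$ table must be read to distinguish the multiplication table of a group from a table that is $\varepsilon$-far from every group on the same set? The best known upper bounds were $\tilde O(n+1/\varepsilon)$ for groups and $\tilde O(\sqrt n+1/\varepsilon)$ for abelian groups. The best lower bound was $\Omega(\log n)$. We determine the answer for every $n$, up to polylogarithmic factors. It is $\kappa(n)+1/\varepsilon$, where $\kappa$ is an explicit arithmetic function. The maximal order of $\kappa(n)$ is $n^{1/5}$, and $\kappa(n)\le\log n$ for almost all $n$. The same answer holds for abelian, nilpotent and solvable groups.

## 1. Introduction

Let $S=\{1,\dots,n\}$, and let $\mathcal C$ be a class of groups. A table $f:S\times S\to S$ is *$\varepsilon$-far from $\mathcal C$* if it differs in more than $\varepsilon n^2$ entries from every operation that makes $S$ a group in $\mathcal C$.

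A *tester* knows $n$ and $\varepsilon$ and queries entries of $f$. It must accept groups in $\mathcal C$ and reject $\varepsilon$-far tables, each with probability at least $2/3$. Let $Q_{\mathcal C}(n,\varepsilon)$ be the least number of queries of a tester. The notation $\tilde O$ hides powers of $\log n$.

### Previous results

The problem goes back to Ergün, Kannan, Kumar, Rubinfeld and Viswanathan [EKKRV]. For constant $\varepsilon$, the bounds are as follows.

| Source | Class | Queries |
|---|---|---|
| Ergün et al. [EKKRV] | groups, abelian groups | $\tilde O(n^{3/2})$ |
| Goldreich and Tauber [GT] | groups, abelian groups | $\tilde O(n)$ and $\Omega(\log n)$ |
| Bshouty [Bs1] | abelian groups | $\tilde O(n^{1/2})$ |
| **This paper** | all, solvable, nilpotent or abelian groups | $\tilde O(n^{1/5})$, and $\Omega(n^{1/5})$ for infinitely many $n$ |

Polynomial lower bounds were known for certain proper subclasses of abelian groups [LY, Bs1]. Those proofs distinguish one abelian group from another, so they do not apply to the classes considered here. Friedl, Ivanyos and Santha [FIS] gave a polylogarithmic tester for abelian groups under *edit* distance, where the nearby group may have a different order.

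### New results

Write $n_p$ for the largest power of the prime $p$ dividing $n$. For positive integers $m\ne n$, put
$$
\lambda(n,m)=\min\Big\{\frac{n}{|m-n|},\ \min_{p:\,m_p\ne n_p}\sqrt{\min(m_p,n_p)}\Big\},
\qquad
\kappa(n)=\max_{m\ne n}\lambda(n,m).
$$
The maximum exists, since $\lambda(n,n+1)=1$ and $\lambda(n,m)<1$ for $m>2n$.

**Theorem 1.** Let $\mathcal C$ be the class of all groups, or of all solvable, nilpotent or abelian groups. There is an absolute constant $C$ such that, for all $n$ and all $n^{-2}\le\varepsilon\le 1/100$,
$$
\max\Big\{\frac{\kappa(n)}{20},\frac1{12\varepsilon}\Big\}
\le Q_{\mathcal C}(n,\varepsilon)\le
C\Big(\kappa(n)\log^C n+\frac{\log n}{\varepsilon}\Big).
$$

**Proposition 2.**

1. $\kappa(n)\le\max\{2,n^{1/5}\}$ for all $n$.
2. $\kappa(n)\ge n^{1/5}/600$ for infinitely many $n$.
3. $\kappa(n)\le2$ if $n$ is squarefree or a prime power. Also, $\kappa(n)\le\log n$ for a set of $n$ of density one.

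Thus the optimal worst-case exponent is $1/5$, while $\operatorname{polylog}(n)/\varepsilon$ queries suffice for almost every $n$.

For abelian, nilpotent and solvable groups, we also obtain running *time* $\tilde O(n^{1/5}+1/\varepsilon)$. For the class of all groups, one subroutine uses exhaustive search between queries, and we claim only the query bound. Only that case uses the classification of finite simple groups.

### Method and credits

Our use of inverses has a parallel in the Random Signs Test of Kelman, Meir, Nayak and Raskhodnikova [KMNR] for homomorphisms between known groups. Their key idea is to test *signed* products, which contain inverses. Factors can then be moved across an equation and cancelled, so self-correction works in arbitrary nonabelian groups.

In our setting the operation is unknown. The table supplies no inverses, so we use $x^{n-1}$ as a formal inverse. Testing associativity and two signed identities then replaces any collision test for cancellativity. A correction argument with signed products produces a group $G$ of order close to $n$ (Section 3).

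It remains to decide whether $|G|$ is *exactly* $n$. As in the sample-based tester of [KMNR], we work with the group generated by a small random sample. We compare $|G|$ with $n$ one prime at a time (Section 4). The two terms in $\lambda(n,m)$ are the costs of the two ways to notice that $|G|=m\ne n$: finding a violated identity, or measuring a Sylow subgroup by collisions.

We use ideas from several sources:

- Levi proved that an almost associative Latin square is close to a group of nearly the same size (see [GL]). Theorem 3 has linear error bounds and no Latin-square hypothesis.
- Forming a group from clusters of almost-symmetries follows Kun and Thom [KT].
- The descent in Lemma 6 adapts the "blind descent" of Beals and Babai (see [BB]).
- Lemma 8 implements Schur–Zassenhaus averaging.
- The lower bound uses the generic-group simulation found in [Sh, LY, Bs2].

## 2. Proof of Proposition 2

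Suppose $\lambda=\lambda(n,m)>2$. Then $n/2<m<3n/2$, so neither of $m,n$ divides the other. Hence there are primes $p,q$ with $m_p<n_p$ and $m_q>n_q$. By definition, $m_p,n_q\ge\lambda^2$. Therefore
$$
\lambda^4\le m_pn_q\le\gcd(m,n)\le|m-n|\le n/\lambda,
$$
which proves (1).

In this situation $p^2q$ divides $n$, so $n$ is neither squarefree nor a prime power. Also $n_p/p\ge\lambda^2$, so $d^2\mid n$ for some integer $d\ge\lambda$. For each integer $L\ge2$, the set $\{n:\kappa(n)>L\}$ therefore has upper density at most $\sum_{d>L}d^{-2}\le1/L$. This proves (3).

Maynard [Ma] proved that there are infinitely many pairs of primes $q<p\le q+600$. Take $n=p^3q^2$ and $m=p^2q^3$. Then
$$\lambda(n,m)=\min\{p/(p-q),\,q\}\ge p/600\ge n^{1/5}/600,$$
which proves (2). ∎

## 3. Signed identities force a group

Write $xy=f(x,y)$. Let $\iota:S\to S$ be any function, and consider the identities
$$
x(yz)=(xy)z,\qquad \iota(x)(xy)=y,\qquad (xy)\iota(y)=x. \tag{1}
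$$
For fixed $x$, let $a_x,b_x,c_x$ be their respective failure probabilities over uniform $y,z$. Put
$$\delta=\mathbb E_x(a_x+b_x+c_x).$$

Call $x$ *good* if $a_x+b_x+c_x\le10^{-3}$. At most a $1000\delta$ fraction of the elements are not good. Call a pair $(x,y)$ *sound* if $x$, $y$ and $xy$ are good and $\Pr_z[x(yz)\ne(xy)z]\le1/4$.

**Theorem 3.** If $\delta\le10^{-5}$, there are a group $G$ and an injection $\varphi$ from the good elements into $G$ such that:

- (a) $\big||G|-n\big|\le4000\delta n$;
- (b) $\varphi(xy)=\varphi(x)\varphi(y)$ for every sound pair;
- (c) at most $4000\delta n^2$ pairs are not sound.

*Proof.* Let $d$ be normalized Hamming distance between maps $S\to S$. For a permutation $\sigma$ of $S$, define
$$\Delta(\sigma)=\Pr_{y,z}[\sigma(yz)\ne\sigma(y)z].$$
Permutations preserve the uniform distribution, so
$$\Delta(\sigma\tau)\le\Delta(\sigma)+\Delta(\tau),\qquad \Delta(\sigma^{-1})=\Delta(\sigma). \tag{2}$$

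*Rows are nearly permutations.* By the second identity in (1), the row $L_x:y\mapsto xy$ is injective on a set of density $1-b_x$. Choose a permutation $\pi_x$ with $d(\pi_x,L_x)\le b_x$. The pair $(y,\pi_y(z))$ is uniform on $S^2$. Hence
$$(y,yz)\text{ is within total variation distance }\delta\text{ of uniform}. \tag{3}$$
Replacing $\pi_x$ by $L_x$ on both sides of the equation defining $\Delta$ gives
$$\Delta(\pi_x)\le a_x+2b_x+\delta.$$
Thus $\mathbb E_x\Delta(\pi_x)\le3\delta$, and $\Delta(\pi_x)\le1/300$ when $x$ is good.

*Clusters.* Let $\sigma,\tau$ be permutations with agreement set $B$, and let $u=d(\sigma,\tau)$. If $y\in B$ and $yz\notin B$, then $\sigma$ or $\tau$ violates the equation defining $\Delta$ at $(y,z)$. By (3),
$$u(1-u)\le\Delta(\sigma)+\Delta(\tau)+\delta.$$
On $W=\{\sigma:\Delta(\sigma)\le1/100\}$, every distance is therefore at most $0.021$ or at least $0.979$. So "distance less than $1/2$" is an equivalence relation on $W$. Let $G$ be the set of classes, and write $[\sigma]$ for the class of $\sigma$.

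*Correction by a signed product.* Let $\sigma\in W$. Call $y$ *typical for $\sigma$* if $y$ and $\sigma(y)$ are good and $\Pr_z[\sigma(yz)\ne\sigma(y)z]\le1/20$. The fraction of atypical $y$ is at most
$$2000\delta+20\Delta(\sigma)<1/4. \tag{4}$$
For typical $y$,
$$d(\sigma\pi_y,\pi_{\sigma(y)})\le 1/20+2\cdot10^{-3}<1/2. \tag{5}$$
The mean of $\Delta(\pi_y)+\Delta(\pi_{\sigma(y)})$ over all $y$ is at most $6\delta$. By (4), this sum is at most $8\delta$ for some typical $y$. By (2) and (5), the signed product $\pi_{\sigma(y)}\pi_y^{-1}$ then lies in $[\sigma]$ and has $\Delta\le8\delta$. Hence *every class has a representative with $\Delta\le8\delta$.*

*The group.* Define $[\sigma][\tau]=[\sigma\tau]$, using representatives with $\Delta\le1/300$. The product lies in $W$ by (2). Changing the representatives moves it by at most $0.042$, so the operation is well defined. Associativity follows by using representatives with $\Delta\le8\delta$, since their pairwise products still have $\Delta\le1/300$. The identity is $[\mathrm{id}]$, and the inverse of $[\sigma]$ is $[\sigma^{-1}]$.

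For good $x$, put $\varphi(x)=[\pi_x]$. Suppose $\varphi(x)=\varphi(x')$. Then $\pi_x$ and $\pi_{x'}$ agree at more than half of all $y$. Discard the $y$ where either permutation differs from its row, or where the third identity in (1) fails for $x$ or $x'$. These have density at most $2\cdot10^{-3}$. At any remaining point of agreement,
$$x=(xy)\iota(y)=(x'y)\iota(y)=x'.$$
So $\varphi$ is injective.

*Proof of (b) and (c).* For a sound pair,
$$d(\pi_x\pi_y,\pi_{xy})\le b_x+b_y+1/4+b_{xy}<1/2,$$
which gives (b). By (3) and Markov's inequality, the fraction of unsound pairs is at most $3000\delta+\delta+4\delta$, which gives (c).

*Proof of (a).* Let $A$ be the image of $\varphi$. Then $|G|\ge|A|\ge(1-1000\delta)n$.

For the upper bound, write any $g\in G$ as $[\sigma]$ with $\Delta(\sigma)\le8\delta$. By (4) and (5), at least $(1-2160\delta)n$ elements $a\in A$ satisfy $ga\in A$. Summing over $g$ gives
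$$|G|(1-2160\delta)n\le|A|^2\le n^2.$$
Hence $|G|\le(1+4000\delta)n$. ∎

## 4. Checking the order of a black-box group

In this section, $G$ is a group of order at most $2n$, given by $O(\log n)$ generators. An *operation* is a multiplication, an inversion or an equality test. Elements have unique labels, so repetitions in a list can be counted without further operations. We assume that $n$ is large.

**Theorem 4.** Given $n$ and $1\le\theta\le n$, there is a randomized algorithm using $\theta\operatorname{polylog}n$ operations with the following guarantees, each holding with probability $1-o(1)$.

- It accepts if $|G|=n$.
- It rejects if some prime $p$ satisfies $|G|_p\ne n_p$ and $\min(|G|_p,n_p)\le\theta^2$.

### 4.1 Tools

A *program* is a straight-line program built from multiplications and inversions. We use four published results.

**(F1)** [Ba] Fix a constant $c$. For all $k,N$ there is an efficiently samplable distribution on programs $w$ in $k$ variables, of length $(k\log N)^{O(1)}$, with the following property. For every group $\langle x_1,\dots,x_k\rangle$ of order at most $N$, the element $w(x)$ is within total variation distance $N^{-c}$ of uniform. The distribution does not depend on the group, because Babai's algorithm only multiplies and inverts.

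**(F2)** [BCFLS] Generators for the normal closure of a subgroup of a black-box group can be computed in Monte Carlo polynomial time.

**(F3)** [BPS] For every nonabelian finite simple group $T$ and every prime $r$, the proportion of elements of order prime to $r$ is $\Omega(1/\log|T|)$. More precisely, it is at least $1/(2d)$ for classical groups of dimension $d$, is $\Omega(d^{-1/2})$ for $A_d$, and is bounded below by a positive constant otherwise.

**(F4)** [KLST] There are at most two finite simple groups of any given order, up to isomorphism.

Call a procedure *cheap* if it uses $\operatorname{polylog}n$ operations and its error probability can be made smaller than any fixed inverse power of $n$. We call such procedures polynomially many times, so a union bound covers all their errors. Every procedure is stopped at its prescribed operation bound.

We use (F1) with $N=4n^2$. Subgroups are stored by generators. Using (F1), we replace each generating set we compute by $O(\log n)$ random elements of the same subgroup.

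By (F2), it is cheap to compute commutators of normal subgroups, derived series and lower central series. In particular, it is cheap to test solvability and nilpotency.

Let $\operatorname{Rad}H$ be the largest solvable normal subgroup of $H\le G$. An element lies in $\operatorname{Rad}H$ exactly when its normal closure in $H$ is solvable. Thus we can compute in $H/\operatorname{Rad}H$ with a cheap equality test.

**Element orders.** Whenever we need the order of $g$, or of its image in such a quotient, we first check that $g^n=1$. If this fails, then $|G|\ne n$ and we reject. Otherwise the order is found cheaply from the factorization of $n$. Up to such a rejection, the run coincides with a run that has an order oracle. We state Lemmas 5–7 with that oracle.

**Kernels.** A *marked group* $(\Gamma,t)$ is a group with a generating tuple. Call it *explicit* if the algorithm knows it completely, so that computing in it costs no operations.

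Let $K=\langle x_1,\dots,x_k\rangle$, and let $(\Gamma,t)$ be explicit, with $k$ generators and $|\Gamma|\le2n$. By (F1), every $\gamma\in\Gamma$ equals $\omega_\gamma(t)$ for some short program $\omega_\gamma$; fix one for each $\gamma$. A *random relator* is the element
$$w(x)\,\omega_{w(t)}(x)^{-1}\in K,$$
where $w$ is drawn from (F1).

Suppose $x_i\mapsto t_i$ defines a homomorphism $\psi$. The map $g\mapsto g\,\omega_{\psi(g)}(x)^{-1}$ sends each coset of $\ker\psi$ bijectively onto $\ker\psi$. So random relators are nearly uniform in $\ker\psi$, and $O(\log n)$ of them generate it with high probability.

### 4.2 Reduction to a solvable subgroup

By (F3), we can fix $\beta=\Theta(1/\log n)$ with the following property. In every nonabelian simple group of order at most $2n$, each element order is taken by at most a $1-\beta$ fraction of the elements. For an order greater than $1$, apply (F3) to one of its prime divisors.

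**Lemma 5 (learning a simple quotient).** Let $K=\langle x_1,\dots,x_k\rangle$, with $|K|\le2n$ and $k\le\operatorname{polylog}n$. There is a cheap procedure that outputs an explicit marked nonabelian simple group of order at most $2n$, with the following guarantee. If $\psi:K\to T_0$ is an epimorphism onto a nonabelian simple group and
$$\Pr_{g\in K}[\operatorname{ord}g\ne\operatorname{ord}\psi(g)]\le\beta/4, \tag{6}$$
then the output is isomorphic to $(T_0,\psi(x))$ as a marked group.

*Proof.* By (F4), there are at most $2(2n)^{k+1}$ candidates $(T,t)$ up to isomorphism. Give each candidate the score
$$\Pr_w[\operatorname{ord}w(x)=\operatorname{ord}w(t)].$$
The candidate $(T_0,\psi(x))$ has score at least $1-\beta/4-1/n$.

For any other candidate, the pairs $(\psi(x_i),t_i)$ generate a subdirect product of $T_0\times T$ that is not the graph of an isomorphism. By Goursat's lemma, they generate all of $T_0\times T$. By (F1), the pair $(w(\psi(x)),w(t))$ is then nearly uniform in this product. Its two coordinates have equal orders with probability at most $1-\beta+1/n$. By (6), the candidate's score is at most $1-3\beta/4+2/n$.

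By Hoeffding's inequality and a union bound, $O(\beta^{-2}k\log n)$ random programs estimate all scores to within $\beta/10$. Output the candidate with the highest estimate. Only the evaluations of $\operatorname{ord}w(x)$ cost operations. ∎

**Lemma 6.** If $X\ne1$, $|X|\le2n$ and $\operatorname{Rad}X=1$, then a nonabelian simple subnormal subgroup of $X$ can be found cheaply.

*Proof.* Maintain a nontrivial subnormal subgroup $K$, starting with $X$. Every such $K$ has trivial solvable radical, and hence trivial centre. We describe a round that replaces $K$ by a nontrivial subnormal subgroup, which is proper unless $K$ is simple. Then $\lceil\log_2 2n\rceil$ rounds suffice.

First replace $K$ by the last term of its derived series, so that $K$ is nontrivial and perfect. Form a list $\Lambda$ of the nonidentity elements among the following:

1. the powers $g^{\operatorname{ord}(g)/r}$, for $O(\beta^{-1}\log n)$ random $g\in K$ and all primes $r\mid\operatorname{ord}g$;
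2. $O(\log n)$ random relators for the marked group returned by Lemma 5;
3. the generators of $K$.

Suppose $K$ is not simple, and let $M\ne1$ be a maximal normal subgroup. Then $K/M$ is nonabelian simple. We claim that $\Lambda$ meets $M$ with high probability.

If (6) fails for $K\to K/M$, then with high probability some sampled $g$ has $\operatorname{ord}(gM)$ a proper divisor of $\operatorname{ord}g$. One of its powers in item 1 lies in $M\setminus\{1\}$. If (6) holds, the relators in item 2 are nearly uniform in $M$. This proves the claim.

Let $N_1,\dots,N_s$ be the normal closures in $K$ of the elements of $\Lambda$. Put $J_1=N_1$ and $J_i=[J_{i-1},N_i]$.

- If some $J_i$ is trivial, take the first such $i$ and output $N_i$. It centralizes $J_{i-1}\ne1$, so it is proper, because $Z(K)=1$.
- Otherwise output $J_s$. It is nontrivial and lies in every $N_i$. If $K$ is not simple, it therefore lies in $M$. ∎

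**Lemma 7.** One can cheaply find generators of a solvable subgroup $R\le G$, together with its exact index $h=[G:R]$.

*Proof.* Given a nonsolvable $H\le G$, we find a proper subgroup and its index in $H$. Repeating this at most $\log_2 2n$ times proves the lemma.

Apply Lemma 6 to $H/\operatorname{Rad}H$, obtaining $K_1$. Distinct nonabelian simple subnormal subgroups commute and generate their direct product. So $K_1$ has $s\le\log_2 2n$ conjugates $K_1,\dots,K_s$, and two conjugates are equal exactly when they do not commute. We can therefore list them cheaply, with generating tuples $Y_1,\dots,Y_s$, and determine how each generator of $H$ permutes them.

Enlarge $Y_j$ to a tuple $Y_j^+$ by appending every $y^x$ such that $x$ is a generator of $H$, $y\in Y_i$ and $K_i^x=K_j$. Apply Lemma 5 to $(K_j,Y_j^+)$. Condition (6) holds for the identity map. We obtain an explicit group $T_j$, together with the images of all entries of $Y_j^+$ under an isomorphism $K_j\to T_j$.

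Through these isomorphisms, conjugation gives a nontrivial homomorphism
$$\psi:H\to\operatorname{Aut}(T_1\times\dots\times T_s).$$
For each generator $x$ of $H$, we know the action of $\psi(x)$ on a generating set of the product. So $\psi(H)$ is an explicit marked group. Random relators give generators of $\ker\psi$, whose index is the known number $|\psi(H)|>1$. ∎

### 4.3 Sylow subgroups without membership tests

**Lemma 8.** Let $R\le G$ be solvable, and suppose we know an integer $E\le2^{\operatorname{polylog}n}$ such that $g^E=1$ for all $g\in R$. For any prime $p$, generators of a Sylow $p$-subgroup of $R$ can be found cheaply.

*Proof.* Write $E=uv$, where $u$ is a power of $p$ and $p\nmid v$. Choose $u^*$ with $uu^*\equiv1\pmod v$. The $p$-part and $p'$-part of an element are fixed powers of it. We write $z^y=y^{-1}zy$ and $[z,y]=z^{-1}z^y$.

Given $H\le R$ that is not a $p$-group, we find a proper subgroup of index prime to $p$. At most $\ell=\lceil\log_2 2n\rceil$ repetitions then give a Sylow subgroup.

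Let $N$ be the normal closure in $H$ of the $p'$-parts of the generators of all terms of the derived series of $H$. Each derived factor of $H/N$ is generated by $p$-elements, so $H/N$ is a $p$-group. In particular, $N=1$ exactly when $H$ is a $p$-group, which gives a stopping test. Otherwise $A=N/N'$ is a nontrivial abelian $p'$-group, since $N$ is solvable and generated by $p'$-elements.

We now reason in $\tilde H=H/N'$. Every step below evaluates a fixed program, so it can be carried out on representatives in $H$. No equality test in $\tilde H$ is needed.

List generators of the lower central terms $\gamma_\ell(H),\dots,\gamma_1(H)$, in that order. Call their images $z_1,\dots,z_r$. Since $\tilde H/A$ is a $p$-group of class at most $\ell$,
$$\langle z_1,\dots,z_r\rangle A=\tilde H,\qquad
[z_i,z_j]\in\langle z_1,\dots,z_{i-1}\rangle A\quad\text{for all }i,j. \tag{7}$$
We change each $z_j$ only within its coset of $A$, which preserves (7). After stage $i$ we will have:

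> $P_i=\langle z_1,\dots,z_i\rangle$ is a $p$-group normalized by every $z_j$.

This holds at the start with $P_0=1$.

*Stage $i$.* Replace $z_i$ by its $p$-part $z$. Let $L$ be the normalizer of $P_{i-1}$ in $\tilde H$, and put $A_0=A\cap L$. All $z_j$ lie in $L$. The subgroups $P_{i-1}$ and $A_0$ are normal in $L$ and have coprime orders. Hence
$$P_{i-1}A\cap L=P_{i-1}\times A_0.$$

Consider $y=z_j$ with $j>i$. By (7),
$$z^y=zab\qquad\text{with }a\in A_0,\ b\in P_{i-1}.$$
We can compute $a$, because it is the $p'$-part of $[z,y]$. The element $za=z^yb^{-1}$ lies in the $p$-group $\langle z^y\rangle P_{i-1}$, so $(za)^u=1$. Define elements of $A_0$ by
$$d_t=z^{-t}(za)^t,\qquad s_t=\prod_{e=0}^{t-1}d_e,\qquad c=s_u^{\,u^*}.$$
We have $d_{t+1}=d_t^{\,z}a$ and $d_u=d_0=1$. Multiplying over $0\le t<u$ gives $s_u=s_u^{\,z}a^u$. Hence $c=c^za$, or equivalently $z^c=za$. Since $c$ commutes with $b$,
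$$z^{yc^{-1}}=(zab)^{c^{-1}}=zb.$$
So $yc^{-1}$ normalizes the $p$-group $P_i=\langle z\rangle P_{i-1}$. Replace $z_j$ by $yc^{-1}$. Doing this for every $j>i$ completes the stage.

The element $s_u$ is cheap to compute by binary expansion of $u$, using
$$s_{t+1}=s_td_t,\qquad s_{2t}=s_t\cdot(z^{-t}s_tz^t)\cdot(d_t)^t.$$
The second formula follows from $d_{t+e}=z^{-t}d_ez^td_t$.

After stage $r$, the group $P_r$ is a $p$-group with $P_rA=\tilde H$. Its preimage in $H$ has index $|A|$, which is greater than $1$ and prime to $p$. This preimage is generated by $N'$ and our representatives of the $z_j$. ∎

### 4.4 Proof of Theorem 4

Find $R$ and $h$ by Lemma 7. Reject unless $h\mid n$ and $g^n=1$ for every computed generator $g$ of every derived term of $R$. If these checks pass, the exponent of $R$ divides $E=n^{\lceil\log_2 2n\rceil}$. In particular, every prime dividing $|G|$ divides $n$.

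For each prime $p\mid n$, find a Sylow $p$-subgroup $P$ of $R$ by Lemma 8. Then $|G|_p=h_p|P|$.

For each power $M\le\theta^2$ of $p$, including $M=1$, we decide between $|P|\le M$ and $|P|\ge2M$. Draw $s=\lceil20\theta\rceil$ independent elements of $P$, and count the equal pairs. For uniform samples, the equality indicators are pairwise independent. So the count has mean $\binom s2/|P|$ and variance at most its mean.

Put $\mu=\binom s2/M\ge190$, and compare the count with $3\mu/4$. By Chebyshev's inequality, the decision is wrong with probability at most $16/\mu<1/10$. Take the majority of $O(\log n)$ repetitions. The sampling error from (F1) is negligible.

In this way we either determine $|P|$ or learn that $|P|>\theta^2$. In the first case, require $h_p|P|=n_p$. In the second, require $n_p>\theta^2$. Accept if all requirements hold.

If $|G|=n$, they all hold. Conversely, if they all hold, then for every prime $p$ either $|G|_p=n_p$ or both numbers exceed $\theta^2$. The total cost is $\theta\operatorname{polylog}n$ operations. ∎

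## 5. The tester

For bounded $n$, read the whole table. Otherwise choose $\theta$ with $\kappa(n)\le\theta\le n$; for Theorem 1, take $\theta=\kappa(n)$. Put
$$\delta_0=10^{-5}\min\{\varepsilon,1/\theta\}.$$
Let $\iota(x)$ be the result of a fixed repeated-squaring computation of $x^{n-1}$ in the table. It costs $O(\log n)$ queries. If the table is a group, then $\iota(x)=x^{-1}$.

**Step 1.** Check (1) on $O(1/\delta_0)$ random triples, and reject on any violation.

If $\delta>\delta_0$, each triple gives a violation with probability at least $\delta/3$. So Step 1 rejects with probability at least $0.9$. For the rest of the analysis assume $\delta\le\delta_0$, and let $G,\varphi$ be as in Theorem 3.

**Simulating $G$.** A good label $x$ represents $\varphi(x)$. These representations are unique, because $\varphi$ is injective. We implement operations as follows, rejecting whenever a check fails.

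- To *certify* a label $x$, check (1) for this $x$ and $O(\log n)$ random pairs $y,z$.
- To multiply certified labels $x,y$, query $xy$ and certify it. Then check $x(yz)=(xy)z$ for $O(\log n)$ random $z$.
- To test equality, compare labels. To test whether $g=1$, test whether $gg=g$.
- To invert $g$, compute $g^{n-1}$ by these checked multiplications, and check that $g^{n-1}g=1$.

A label that is not good, or a pair that is not sound, passes its checks with probability smaller than any desired inverse power of $n$. By Theorem 3(b), except with probability $o(1)$, the simulation agrees exactly with a black box for $G$ until it rejects.

**Step 2.** Draw and certify $O(\log n)$ uniform labels.

As long as the earlier labels generate a proper subgroup, the next label is either not good or outside that subgroup with probability at least $1-|G|/(2n)\ge0.48$. So with probability $1-o(1)$ we either reject or obtain generators of $G$.

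**Step 3.** Using the simulation, check that $G$ is abelian, nilpotent or solvable, if $\mathcal C$ requires it. Then run the algorithm of Theorem 4 with parameter $\theta$, and return its answer.

**Completeness.** If the table is a group in $\mathcal C$, then $\delta=0$ and $\varphi$ is an isomorphism onto $G$. No check in the simulation fails, and the tester accepts with probability $1-o(1)$.

**Soundness.** Suppose the table is $\varepsilon$-far from $\mathcal C$ and $\delta\le\delta_0$. If $G\notin\mathcal C$, we reject with probability $1-o(1)$. So assume $G\in\mathcal C$, and put $m=|G|$.

If $m=n$, extend $\varphi$ to a bijection $S\to G$ and pull back the group operation. By Theorem 3(b) and (c), this changes at most $4000\delta n^2\le\varepsilon n^2$ entries, a contradiction.

Thus $m\ne n$, and Theorem 3(a) gives $n/|m-n|>\theta$. But $\lambda(n,m)\le\kappa(n)\le\theta$. So some prime has $m_p\ne n_p$ and $\min(m_p,n_p)\le\theta^2$. By Theorem 4, we reject with probability $1-o(1)$.

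**Cost.** Step 1 uses $O((\theta+1/\varepsilon)\log n)$ queries. The remaining steps use $\theta\operatorname{polylog}n$ queries. This proves the upper bound in Theorem 1.

For the three classes of solvable groups, take $R=G$ and $h=1$, and omit Section 4.2. Given the factorization of $n$, the remaining work takes polylogarithmic time per query, with collisions counted by sorting. Factoring takes randomized time $n^{o(1)}$ [Di]. Taking $\theta=\max\{2,n^{1/5}\}$ gives running time $\tilde O(n^{1/5}+1/\varepsilon)$.

## 6. The lower bound

In both constructions below, the positive instances are abelian groups and the negative instances are far from all groups. So the bounds hold for all four classes. By Yao's principle, it suffices to show that a deterministic algorithm with too few queries distinguishes the two distributions with advantage less than $1/3$.

### 6.1 The bound $1/(12\varepsilon)$

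Start with the table of $\mathbb Z/n$. Choose a uniform set of $\lfloor\varepsilon n^2\rfloor+1$ cells $(x,y)$ with $y\ne0$, and overwrite each chosen cell by $x$.

A row with $k$ overwritten cells has only $n-k$ distinct values. It needs at least $k$ changes to become a permutation. So the new table is $\varepsilon$-far from every group.

Each cell is overwritten with probability at most $4\varepsilon$. Thus $q$ queries distinguish the new table from the original with advantage at most $4\varepsilon q$, and a tester needs $q\ge1/(12\varepsilon)$.

### 6.2 The bound $\kappa(n)/20$

Write $\kappa=\kappa(n)$. If $\kappa<100$, the previous bound suffices. Otherwise choose $m$ with $\lambda(n,m)=\kappa$, and let $D=\{p:m_p\ne n_p\}$. Then
$$0<|m-n|\le n/\kappa\le n/100,\qquad m_p,n_p\ge\kappa^2\quad\text{for all }p\in D.$$

For $j\in\{m,n\}$, let $A_j$ be the abelian group of order $j$ whose Sylow subgroups are elementary abelian. Write $A_j=U\times B_j$, where $B_j$ is the product of the Sylow subgroups for primes in $D$. The factor $U$ is the same for both values of $j$.

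Define a set $\Omega_j$ of size $n$ as follows.

- If $j=n$, take $A_j$.
- If $j<n$, add $n-j$ dummy elements to $A_j$.
- If $j>n$, delete a uniformly random set of $j-n$ elements from $A_j$.

On $\Omega_j$, put $x\circ y=x+y$ when $x,y,x+y\in A_j\cap\Omega_j$, and $x\circ y=x$ otherwise. Label $\Omega_j$ by a uniformly random bijection with $S$. This defines a distribution $\mathcal D_j$ on tables. Every table from $\mathcal D_n$ is an abelian group.

**Every table from $\mathcal D_m$ is $1/100$-far from all groups.** We use the following form of homomorphism testing [BLR, BCLR]. If a map between finite groups violates the homomorphism identity on a fraction $\rho<1/6$ of pairs, then it is within distance $2\rho$ of a homomorphism.

Suppose that $\circ$ is within distance $1/100$ of a group $H$ on $\Omega_m$. Define $g:A_m\to H$ to be the identity map on $A_m\cap\Omega_m$, and arbitrary elsewhere. Its violation probability is at most
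$$3/100+n^2/(100m^2)<1/20.$$
Hence some homomorphism $A_m\to H$ agrees with $g$ on at least $9/10$ of $A_m$. Its image has at least $0.89m>m/2$ elements, so it is injective. By Lagrange's theorem $m\mid n$, which contradicts $0<|m-n|\le n/100$.

**The distributions are hard to distinguish.** Fix a deterministic algorithm making $q\le\kappa/20$ queries. Put $r=\prod_{p\in D}p$, and let $V$ be the free $\mathbb Z/r$-module on symbols $X_1,X_2,\dots$.

Consider an ideal experiment that attaches formal elements of $U\times V$ to labels.

- When the algorithm uses a label not seen before, attach $(u,X_i)$ to it, where $u\in U$ is uniform and $X_i$ is a new symbol.
- To answer a query, add the two formal elements. If the sum already has a label, return that label. Otherwise attach the sum to a uniformly random unused label and return it.

This experiment does not depend on $j$, and it creates at most $3q$ formal elements.

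Independently of this experiment, substitute independent uniform elements of $B_j$ for the $X_i$. If $j>n$, also choose the deleted set. If $j<n$, flag each new symbol independently with probability $(n-j)/n$. Call the outcome *bad* if two distinct formal elements receive the same value, a value is deleted, or a symbol is flagged.

Formal elements with different $U$-components never receive the same value. Otherwise their difference has a coefficient that is nonzero modulo some $p\in D$. The $p$-component of its value is then uniform in a group of order $j_p\ge\kappa^2$. Therefore
$$\Pr[\text{bad}]\le\binom{3q}{2}\frac1{\kappa^2}+3q\,\frac{|j-n|}{n}. \tag{8}$$

Now expose the random labelling in $\mathcal D_j$ only as it is needed. A new sum receives a uniform unused label, just as in the ideal experiment. A new label chosen by the algorithm receives a uniform unexposed element of $\Omega_j$. Sample that element by drawing uniformly from $A_j\cup\Omega_j$, and drawing again if the result is exposed or deleted.

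Couple the first draw with the value of $(u,X_i)$, letting a flag correspond to a dummy element. Unless the outcome is bad, no second draw is needed, every answer is given by addition in $A_j$, and the two transcripts coincide.

Apply (8) for $j=n$ and for $j=m$. The transcripts under $\mathcal D_n$ and $\mathcal D_m$ have total variation distance at most
$$\frac{9q^2}{\kappa^2}+\frac{3q}{\kappa}\le\frac9{400}+\frac3{20}<\frac13.$$
This completes the proof of Theorem 1. ∎
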